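# COHOMOLOGY OF FANO VARIETIES WITH NEF TANGENT BUNDLE IN POSITIVE CHARACTERISTIC

Claude

*Autonomous unpublished manuscript*

## § 0. Introduction

Mori proved that, in any characteristic, projective spaces are the only smooth projective varieties with ample tangent bundle. Campana and Peternell [CP] conjectured that the Fano varieties whose tangent bundle is merely nef are exactly the flag spaces. Over the complex numbers this has recently been established by Jiang and Li [JL].

In positive characteristic the question is open ([KW], Question 1.8). The answer is affirmative in dimension at most three [W], for fourfolds of Picard number at least two [TW], for complete intersections [Fu], and for varieties with enough $\mathbf P^1$–fibrations [GS]. In general even its first cohomological consequences have remained open. Does such a variety have vanishing odd cohomology? Does its cohomology ring have as many relations as generators, as in Borel's presentation? Is its number of points over large finite fields given by a polynomial? The corresponding step over $\mathbf C$ ([JL], Theorem 2.1) rests on the Hodge–Riemann relations, and our varieties are not known to lift to characteristic zero.

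We answer these three questions in all dimensions and all positive characteristics. The ground field $k$ is algebraically closed of characteristic $p>0$, and $H^*$ denotes étale cohomology with coefficients in $K=\overline{\mathbf Q}_\ell$, $\ell\ne p$.

**0.1. Definition.** *Let $X$ be a smooth connected projective variety.*

*a). The bundle $T_X$ is nef if $\mathcal O(1)$ has non–negative degree on every curve in $\operatorname{Proj}\operatorname{Sym}T_X$.*

*b). $X$ is convex if $u^*T_X$ is generated by sections for every $u:\mathbf P^1\to X$.*

The first condition implies the second. The following facts are proved in [Ko], V.2.13, and [KW], Theorem 1.3 and Corollary 1.4.

**0.2. Theorem.** *A Fano variety with nef tangent bundle is rationally chain connected and simply connected, and it contains a rational curve $u$ with $u^*T_X$ ample.*

Our result is the following.

**0.3. Theorem.** *Let $X$ be a smooth Fano variety of dimension $n\ge 1$ over $k$ with nef tangent bundle.*

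*a). The odd cohomology of $X$ vanishes, and*
$$H^*(X)\cong K[x_1,\dots ,x_r]/(f_1,\dots ,f_r)$$
*for a regular sequence of homogeneous polynomials $f_1,\dots,f_r$.*

*b). Put $\deg x_i=2d_i$ and $\deg f_i=2e_i$. Then*
$$P_X(t):=\sum_j \dim H^{2j}(X)\,t^j=\prod_{i=1}^r\frac{1-t^{e_i}}{1-t^{d_i}}.$$
*For given $n$ this polynomial belongs to a finite list independent of $p$, and $n+1\le\chi(X)\le 2^n$.*

*c). If $X$ is defined over $\mathbf F_q$, every eigenvalue of Frobenius on $H^{2j}(X)$ is $q^j$ times a root of unity. Thus $|X(\mathbf F_{q^m})|=P_X(q^m)$ for all sufficiently divisible $m$.*

We do not prove that $X$ is homogeneous.

For a flag space, a polynomial ring mapping onto the cohomology is supplied by the group. We obtain a substitute from the spaces of stable maps of genus zero, by cutting off and grafting trees of rational curves. In § 1 we define a filtered ring $S$ mapping onto $H^*(X)$, whose graded pieces are free $H^*(X)$–modules. In § 2 we show that $S$ is a free algebra. In § 3 we deduce that the minimal model of $H^*(X)$ has finitely many generators. In § 4 we count them with the help of a reduced point in the spectrum of quantum cohomology.

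Several ideas are borrowed. Our grafting operators resemble the correspondences of Finkelberg and Kuznetsov [FK] for flag spaces. The use of derivations to recognize a polynomial ring is due to Erman, Sam and Snowden [ESS]. In § 3 we adapt the method of Briggs and Iyengar ([Br], [BI]), who exploit André–Quillen classes factoring through perfect complexes, and combine it with the mapping theorem as in [FHT1]. The end of the proof is related to the theorem of [HMT] that semisimple quantum cohomology forces Hodge–Tate type.

## § 1. Local classes on the space of stable graphs

**1.1. Conventions.** In §§ 1–3 we assume only that $X\subset\mathbf P^R$ is convex, rationally chain connected and simply connected, of dimension $n\ge1$. Put $H=H^*(X)$. Tate twists are omitted until 4.4.

The stack $\overline{\mathcal M}_{0,m}(X,d)$ of stable maps of degree $d$ is proper, with finite diagonal and projective coarse space [AO]. By convexity it is smooth over the stack of prestable curves, and evaluation at any one marked point is a smooth morphism (cf. [BM], [FP]). The same applies to the target $\mathbf P^1\times X$.

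Inseparable maps may have infinitesimal automorphisms, but this does not affect cohomology with coefficients in $K$. With or without compact supports, it agrees with that of the coarse space. Poincaré duality, base change and Gysin maps are available as usual ([LO], [O]). Weights are defined by spreading out over a finitely generated ring. For a proper stack with finite diagonal, $H^j$ has weights $\le j$, and it is pure of weight $j$ if the stack is smooth.

**1.2. Graphs and tails.** Following Givental [Gi], put
$$G_d=\overline{\mathcal M}_{0,0}(\mathbf P^1\times X,(1,d))\quad(d\ge0),\qquad U_e=\overline{\mathcal M}_{0,1}(X,e)\quad(e\ge1).$$
In particular, $G_0=X$. Points of $G_d$ will be called *graphs*. One component of a graph projects isomorphically to $\mathbf P^1$ and defines its *main map* $\mathbf P^1\to X$. Every node cuts off a subtree not containing this component. We call it a *tail*. It is a point of some $U_e$, and it lies over a single point of $\mathbf P^1$.

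Let $\pi:C_d\to G_d$ be the universal curve, that is, the stack of one–pointed graphs. The smooth stack
$$E_{d,e}=C_d\times_XU_e$$
classifies graphs of degree $d+e$ with a chosen tail of degree $e$. There are two morphisms
$$\alpha:E_{d,e}\to G_{d+e},\qquad \beta:E_{d,e}\to G_d .$$
The first forgets the choice, and is finite and unramified. The second removes the tail. We write $G,C,E$ for the disjoint unions over all degrees.

Both $C$ and $E$ map $PGL(2)$–equivariantly to $\mathbf P^1$. Denote by $C(a),E(a)$ their fibers over $a\in\mathbf P^1(k)$, and by $\omega$ the class of a fiber. For $a'\ne a$, the unipotent subgroup fixing $a'$ gives
$$E\setminus E(a')\cong\mathbf A^1\times E(a),\tag{1.1}$$
and similarly for $C$. In particular the fibers are smooth.

**1.3. Classes as functions.** Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $k$. Put
$$\mathcal H=\varinjlim H^*(T),$$
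the filtered limit over all projective $k$–schemes $T$ equipped with an $\Omega$–point. By [dJ] we may restrict to smooth connected $T$ with a generic point.

A class $c$ on a projective scheme $Z$ has a value $c(z)\in\mathcal H$ at every $z\in Z(\Omega)$. If $\deg c>0$, its values at $k$–points vanish. For a stack we use its coarse space.

**1.3.1. Lemma.** *a). A class $c\in H^j(Z)$ vanishes as a function if and only if it lies in the part of weight $<j$. In particular, on a smooth proper stack as in 1.1 a class is determined by its values.*

*b). Let $Z'\to Z$ be a surjection of projective schemes, and let $c'\in H^j(Z')$ be constant on the fibers of $Z'(\Omega)\to Z(\Omega)$. Then the induced function on $Z(\Omega)$ is given by a class in $H^j(Z)$.*

**Proof.** Inverse image under a surjection of smooth projective varieties is injective. So a class on such a variety is determined by its value at a generic point.

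Choose a proper hypercovering $Z_\bullet\to Z$ with smooth projective terms, such that $Z_0\to Z$ factors through $Z'$. As in [D], its spectral sequence degenerates at $E_2$ by weights. Hence $H^j(Z)$ modulo weights $<j$ is the equalizer of the two maps $H^j(Z_0)\to H^j(Z_1)$. Both assertions follow. ∎

**1.3.2. Lemma.** *For every $e$ there are finitely many homogeneous classes $b_\nu\in H^*(U_e)$ with the following properties.*

*a). For every $T\to X$ they form a basis of $H^*(T\times_XU_e)$ over $H^*(T)$.*

*b). Let $x\in X(\Omega)$ and $c_\nu\in\mathcal H$. If $\sum b_\nu(v)c_\nu=0$ for all $v\in U_e(\Omega)$ over $x$, then all $c_\nu$ vanish.*

**Proof.** The morphism $U_e\to X$ is smooth and proper, and $X$ is simply connected. So the higher direct images of $K$ are constant, and the Leray spectral sequence degenerates by weights. Take classes $b_\nu$ restricting to a basis on a fiber. Then a) is the Leray–Hirsch theorem.

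For b), represent $x$ and the $c_\nu$ on a smooth projective $T$ with generic point $t$. The stack $T\times_XU_e$ is smooth, and each of its components has a generic $\Omega$–point over $t$. Hence the class $\sum b_\nu c_\nu$ vanishes on it, and a) applies. ∎

We fix these bases for all $e$.

**1.4. Local classes.** A class $s\in H^j(G)$ is a sequence of classes $s_d\in H^j(G_d)$.

**1.4.1. Definition.** *The class $s$ is local if $\alpha^*s=\beta^*s$ on $E(\infty)$. Equivalently, its value does not change when a tail is attached to a graph over $\infty$.*

The connected group $PGL(2)$ acts trivially on cohomology. Therefore $\infty$ can be replaced here by any point of $\mathbf P^1(k)$.

Local classes form a graded commutative algebra $S=\bigoplus S^j$. Let $J_d$ be the ideal of those vanishing on $G_0,\dots ,G_{d-1}$. The quotients $S/J_d$ are finite–dimensional, and $S^j=\varprojlim\,(S/J_d)^j$.

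**1.4.2. Theorem.** *a). The map $s\mapsto s_0$ identifies $S/J_1$ with $H$.*

*b). For $d\ge1$ we have $J_d/J_{d+1}\cong H^{*-4}(U_d)$, where $S$ acts through $H$. This is a free $H$–module of finite rank.*

*c). $J_dJ_e\subset J_{d+e}$.*

**Proof.** For $\gamma\in H$ and $b\in H^*(U_e)$ put
$$y(\gamma)=\pi_*(\gamma\,\omega),\qquad y(b)=\alpha_*(b\,\omega),$$
omitting the obvious inverse images. These are direct images from $C(0)$ and $E(0)$ respectively.

They are local. Indeed, the two families of graphs over $E(\infty)$ induced by $\alpha$ and $\beta$ coincide over $\mathbf P^1\setminus\{\infty\}$. So the two base changes of $C(0)\to G$ coincide, and so do those of $E(0)\to G$. They classify graphs with a chosen tail over $\infty$ and a chosen point, or tail, over $0$. Such stacks are smooth of the expected dimension, so base change for Gysin maps applies.

Since $y(\gamma)_0=\gamma$, we get a).

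For $b\in H^*(U_d)$ we have $y(b)\in J_d$ and $y(b)_d=\iota_*b$, where
$$\iota:U_d=E_{0,d}(0)\to G_d .$$
Let $Z\subset G_d$ be the closed set of graphs having a tail over $\infty$, and let $G^\circ$ be its complement. We claim that
$$\iota^*:H^*(G^\circ)\to H^*(U_d)\quad\text{is an isomorphism.}\tag{1.2}$$

The map $C_d\to G_d\times\mathbf P^1$ is an isomorphism outside a subset of codimension two in the smooth target. Hence the inverse image of $\mathcal O_X(1)$ and its $R+1$ sections extend to $G_d\times\mathbf P^1$. This gives Givental's morphism $\mu$ from $G_d$ to the projective space of $(R+1)$–tuples of binary forms of degree $d$. The common zeros of $\mu(u)$ are precisely the points over which $u$ has a tail: away from the common zeros the map $C_d\to X$ factors through $G_d\times \mathbf P^1$, and stability excludes tails.

Thus $G^\circ$ is the inverse image of the set of tuples having no common zero at $\infty$. This set is a vector bundle over $\mathbf P^R$, and the torus fixing $0$ and $\infty$ contracts it to the zero section. The inverse image of the zero section consists of graphs with constant main map and with tails only over $0$. It is the bijective image of $U_d$. Now (1.2) follows from proper base change and the contraction lemma ([Bd], Lemma 6), which says that an equivariant complex has the same cohomology on such a bundle and on its zero section.

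Dualizing (1.2), we get $H^{j-4}(U_d)\cong H^j_c(G^\circ)$. This group is pure of weight $j$, so the map to it from $H^{j-1}(Z)$ vanishes. We obtain an exact sequence
$$0\to H^{j-4}(U_d)\xrightarrow{\ \iota_*\ }H^j(G_d)\to H^j(Z).$$
If $s\in J_d$, then by locality $s_d$ vanishes on $Z$ as a function. The image of $H^j(G_d)$ in $H^j(Z)$ is pure, so $s_d|_Z=0$ by Lemma 1.3.1. Hence $s_d=\iota_*b$ for a unique $b$. For any $s'\in S$, locality also gives $s'_d\cdot\iota_*b=\iota_*(s'_0b)$. Together with Lemma 1.3.2 this proves b).

By b), for $d\ge1$ every element of $J_d$ is a series of classes $y(b)$ coming from $U_m$, $m\ge d$. Let $b$ and $b'$ come from $U_m$ and $U_{m'}$. Compute $y(b)$ using the fiber over $0$, and $y(b')$ using the fiber over $\infty$. On graphs of degree less than $m+m'$ their supports are disjoint. This proves c). ∎

Notice that $S^0=K$ and $S^1=H^1(X)=0$.

## § 2. Derivations of the ring of local classes

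**2.1. A moving tail.** For $s\in S$ put
$$\delta s=\alpha^*s-\beta^*s\in H^*(E).$$
This class vanishes on $E(0)$ and on $E(\infty)$. By (1.1) it vanishes on both open sets $E\setminus E(\infty)$ and $E\setminus E(0)$. They cover $E$, so $\delta s\cdot\delta s'=0$ for all $s,s'$. Therefore
$$\delta(ss')=\delta s\cdot\beta^*s'+\beta^*s\cdot\delta s'.\tag{2.1}$$
Using Lemma 1.3.2, write on $E_{d,e}$
$$\delta s=\sum_\nu b_\nu\,\delta_\nu s,\qquad\delta_\nu s\in H^*(C_d),$$
and put
$$\partial_\nu s=\pi_*\delta_\nu s\in H^*(G).$$

**2.1.1. Proposition.** *Each $\partial_\nu$ is a continuous graded derivation of $S$, of negative degree $-2-\deg b_\nu$.*

**Proof.** The Leibniz rule follows from (2.1) and the projection formula. The class $(\partial_\nu s)_d$ depends only on $s_d$ and $s_{d+e}$, which gives continuity. It remains to check that $\partial_\nu s$ is local.

Map a smooth projective variety $T$ to $E(\infty)$. Let $\mathcal C'$ and $\mathcal C$ be the curves over $T$ induced by $\alpha$ and $\beta$, and let $\kappa:\mathcal C'\to\mathcal C$ be the contraction. Each curve carries an inverse image of $\delta_\nu s$. Denote these by $c'$ and $c$.

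At a point of $\mathcal C'$ over $\infty$, both $c'$ and $\kappa^*c$ vanish. At any other point, attach a tail $v$ to both graphs. The two resulting graphs still differ by a tail over $\infty$, so the two values of $\delta s$ agree for every $v$. By Lemma 1.3.2 b), the values of $c'$ and $\kappa^*c$ agree.

By Lemma 1.3.1, the difference $c'-\kappa^*c$ has weight less than its degree. Its direct image in the pure group $H^*(T)$ is therefore zero. Since $\kappa_*[\mathcal C']=[\mathcal C]$, the classes $c'$ and $c$ have the same direct image. Integration along the fibers of a flat family of curves commutes with base change, so these direct images are $\alpha^*\partial_\nu s$ and $\beta^*\partial_\nu s$. ∎

**2.2. Theorem.** *If $s\in S^j$, $j>0$, and $\partial_\nu s=0$ for all $\nu$, then $s=0$.*

**Proof.** We proceed in three steps.

a). *The value of $s$ depends only on the main map.* We show by induction on $d$ that $\delta s=0$ on all $E_{d,e}$.

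Consider $\rho:C_d\to G_d\times\mathbf P^1$. A fiber of $\rho$ which is not a point is a tail of a graph $u$, attached to its main component. Removing it, we get a graph $u^-$ of smaller degree. Let $u^+$ be obtained from $u$ by attaching a further tail at any point of this fiber. Both $u$ and $u^+$ are obtained from $u^-$ by attaching a single tail. By induction,
$$s(u^+)=s(u^-)=s(u).$$
By Lemma 1.3.2 b), $\delta_\nu s$ vanishes at all points of this fiber.

Thus $\delta_\nu s$ is constant on all fibers of $\rho$, and Lemma 1.3.1 gives
$$\delta_\nu s=\pi^*c_0+\omega\,\pi^*c_1 .$$
Restriction to $C_d(\infty)$ shows that $c_0=0$, and then $c_1=\partial_\nu s=0$.

We may now regard $s$ as a function of maps $\mathbf P^1_\Omega\to X$.

b). *For every $u:\mathbf P^1_\Omega\to X$, the value $s(u\circ\varphi)$ is the same for all $\varphi:\mathbf P^1_\Omega\to\mathbf P^1_\Omega$, including the constant maps.* The argument is in the spirit of the contractibility theorem of [Ga]. We use induction on $d=\deg u$, the case $d=0$ being trivial.

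Since $U_d$ is proper, there is a family of one–pointed stable maps $f:\mathcal C\to X$, over a smooth connected projective base $T$, whose generic member is $(u,\infty)$. The line bundle of the marked section defines a morphism from $\mathcal C$ to the bundle $\mathcal P$ of lines in a rank two vector bundle $\mathcal V$ over $T$. In each fiber it contracts all components except the marked one.

By stability, every component contracted in this way has degree less than $d$ in $X$. The fibers of $\mathcal C\to\mathcal P$ are connected. So the inductive assumption shows that $s(f\circ\psi)$ is the same for all maps $\psi$ from $\mathbf P^1$ into any one of these fibers.

Take $m\ge j/2$, and let $\mathcal Q\to T$ be the bundle of lines in $\mathcal V\otimes H^0(\mathbf P^1,\mathcal O(m))$. After common factors are cancelled, a point $z\in\mathcal Q(\Omega)$ over $t$ defines a map $\varphi_z:\mathbf P^1\to\mathcal P_t$. Lift it to $\psi:\mathbf P^1\to\mathcal C_t$ and put
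$$F(z)=s(f\circ\psi).$$
The lift is unique if $\varphi_z$ is not constant. Otherwise the value does not depend on the lift, by the previous paragraph.

The function $F$ is given by a cohomology class. To see this, use properness of the stack of stable maps to $\mathbf P^1\times\mathcal C$. It provides a smooth projective alteration $\mathcal Q'\to\mathcal Q$ over which the generic lift extends to a family of graphs in $\mathcal C$. The main map of every member lifts the corresponding $\varphi_z$. Indeed, the two rational maps from $\mathcal Q'\times\mathbf P^1$ to $\mathcal P$ coincide, and both are defined at the generic point of every fiber. Composing with $f$ and stabilizing, we get a morphism $\mathcal Q'\to G$ under which $s$ pulls back to $F$. Lemma 1.3.1 b) now applies.

Write $F=\sum_{i\le m}c_i\eta^i$, where $\eta=c_1(\mathcal O_{\mathcal Q}(1))$ and $c_i\in H^{j-2i}(T)$. The constant maps form the Segre subvariety $\mathcal P\times\mathbf P^m\subset\mathcal Q$. On it $\eta=\eta_1+\eta_2$, and $F$ is the inverse image of a class on $\mathcal P$. If $i>0$ were the largest index with $c_i\ne0$, the coefficient of $\eta_2^i$ would be $c_i\neq 0$, a contradiction. So $F$ comes from $T$. Since $m$ can be arbitrarily large, b) follows.

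c). By b), $s(u)=s_0(x)$ for every point $x$ in the image of $u$. Any two points of $X(\Omega)$ are joined by a chain of rational curves, so $s_0$ is a constant function. It vanishes at $k$–points. Hence $s=0$. ∎

**2.3. The structure of $S$.** Choose successively homogeneous elements $x_1,x_2,\dots$ of $S^{>0}$ and integers $r_1\le r_2\le\dots$ such that $x_1,\dots ,x_{r_m}$ minimally generate $S/J_m$, and $x_i\in J_m$ for $i>r_m$.

Let $X_i$ be free graded commuting variables of the same degrees. Denote by $\widehat P^j$ the space of all, possibly infinite, linear combinations of their monomials of degree $j$. Put $\widehat P=\bigoplus\widehat P^j$. Substitution defines a continuous homomorphism $\varepsilon:\widehat P\to S$.

**2.3.1. Theorem.** *The map $\varepsilon$ is an isomorphism, and a homeomorphism in each degree.*

**Proof.** In each degree $\varepsilon$ is an inverse limit of surjections of finite–dimensional spaces. So it is surjective, and it is a homeomorphism whenever it is injective.

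Assume it is injective in degrees $<j$, and let $F\ne0$ be an element of its kernel of degree $j$. By minimality of the generators, $F$ has no linear terms. Let $X_i$ be a variable of the largest degree $a$ occurring in $F$. Then $0<a<j$.

On series in the variables of degree $\le a$, consider the derivations
$$\tilde\partial_\nu=\sum_{\deg X_l\le a}\varepsilon^{-1}(\partial_\nu x_l)\,\frac{\partial}{\partial X_l}.$$
The sum converges because $\partial_\nu x_l\to0$, and $\varepsilon\tilde\partial_\nu=\partial_\nu\varepsilon$. The coefficients have degree $<a$, so $\tilde\partial_\nu$ commutes with $\partial/\partial X_i$ up to sign.

The element $\tilde\partial_\nu F$ lies in the kernel and has degree $<j$, hence it is zero. It follows that $\varepsilon(\partial F/\partial X_i)$ is annihilated by all $\partial_\nu$. Its degree lies strictly between $0$ and $j$. By Theorem 2.2, $\partial F/\partial X_i=0$. This is impossible, since $K$ has characteristic zero. ∎

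**2.3.2. Corollary.** *Let $P$ be the free graded commutative algebra on $X_1,\dots ,X_{r_1}$. For every $c\ge2n$ there is an $m$ such that $S/J_m\to H$ factors through $P/P^{>c}$.*

**Proof.** Putting the remaining variables equal to zero, we get a continuous homomorphism $S\to P$ lifting $S\to H$. In each degree $\le c$ its kernel is open. ∎

## § 3. The minimal model of the cohomology ring

**3.1. Resolutions.** We write $\Lambda V$ for the free graded commutative algebra on $V$. Let $B$ be a finite–dimensional graded commutative algebra with $B^0=K$ and $B^1=0$. It has a minimal free resolution $(\Lambda V,d)\to B$, the bigraded model of [HS].

The generators have an *internal* degree and a *homological* degree. The differential preserves the first, lowers the second by one, and has no linear part. The *total* degree, internal minus homological, governs the signs, and $V^j$ refers to it. With the total grading, $(\Lambda V,d)$ is Sullivan's minimal model of $B$. Each $V^j$ is finite–dimensional, and $V^j=0$ for $j<2$. Any additional grading of $B$ is inherited by the resolution.

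For any free resolution, the homology of the complex of indecomposables is the André–Quillen homology of $B$ with coefficients in $K$. It is functorial in $B$, and for the minimal resolution it equals $V$.

We will lift resolutions from $\operatorname{gr}B$ to $B$ in two situations:

i). $B=S/J_m$, with the decreasing filtration by the ideals $J_w$.

ii). $B$ is a superalgebra with an increasing filtration such that $\operatorname{gr}B=H$ as graded algebras.

The grading of $\operatorname{gr}B$ coming from the filtration will be called the *level*. "Deeper" means of larger level in i) and of smaller level in ii). The following is a form of the filtered model of [HS].

**3.1.1. Lemma.** *Let $(M,d)\to\operatorname{gr}B$ be the minimal resolution. It lifts to a resolution $(M,D)\to B$ such that $(D-d)v$ is strictly deeper than $v$ for every generator $v$. In case i) the internal degree is preserved, and in case ii) its parity.*

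**Proof.** Denote by $M_r$ the part of homological degree $r$. Lift the images of the generators of $M_0$, and write $D$ also for the resulting map $M_0\to B$.

Suppose that $D$ has been defined up to homological degree $r$. The associated graded of
$$M_r\to M_{r-1}\to\dots\to M_0\to B\to0$$
is exact to the right of $M_r$. Let $v$ be a generator of homological degree $r+1$. Then $D(dv)$ is a cycle strictly deeper than $v$. Removing leading terms one after another, we write it as $Dv'$, where $v'\in M_r$ is strictly deeper than $v$. Put $Dv=dv-v'$.

The removal terminates. In case i) only finitely many levels occur in each internal degree, and in case ii) the levels are non–negative. The same argument shows that the resulting complex is a resolution. ∎

From now on $(\Lambda V,d)$ is the minimal resolution of $H$.

**3.2. Proposition.** *Let $j>2n$, and let $\lambda$ be a linear form on $V^j$. There is an integer $N(\lambda)$ with the following property.*

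*Let $A$ be a non–negatively graded commutative algebra with zero differential, such that $A^0=K$ and $A^i=0$ for $0<i\le N(\lambda)$. Then for every morphism of differential graded algebras $\phi:\Lambda V\to A$ there is a $\phi$–derivation $\theta:\Lambda V\to A$ of degree $-j$ with $\theta d=0$ and $\theta|_{V^j}=\lambda$.*

**Proof.** Since $j>2n$, the space $V^j$ lies in positive homological degrees. Let $c\ge 2n$ bound its internal degrees. Choose $m$ by Corollary 2.3.2, and put $B=S/J_m$. The minimal resolution of $\operatorname{gr}B$ has the form
$$M=\Lambda V\otimes\Lambda Y,\qquad Y=\bigoplus_{w\ge1}Y_w,$$
where $w$ is the level.

a). *Each $Y_w$ is finite–dimensional.* The complex $\Lambda Y=K\otimes_{\Lambda V}M$ computes $\operatorname{Tor}^H(K,\operatorname{gr}B)$. This is finite–dimensional, because $\operatorname{gr}B$ is free over $H$ by Theorem 1.4.2. By induction on $w$, the decomposable elements of level $w$ in $\Lambda Y$ form a finite–dimensional subcomplex. The quotient by it is $Y_w$ with zero differential. The long exact sequence proves the claim.

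b). Lift $M$ to $(M,D)\to B$ by Lemma 3.1.1. The ideal $I$ generated by $Y$ is stable under $D$, and $M\to M/I=\Lambda V$ covers $B\to H$. Let $D_1$ be the linear part of $D$. It maps $V\oplus Y$ to $Y$.

The projection from the homology of $(V\oplus Y,D_1)$ to $V$ is the map of André–Quillen homology induced by $B\to H$. It factors through the André–Quillen homology of $P/P^{>c}$. In positive homological degrees, the latter lies in internal degrees $>c$. So the projection vanishes in total degree $j$. Equivalently, $D_1$ embeds $V^j$ into $Y^{j+1}/D_1Y^j$. We can therefore choose a linear form $\zeta$ on $Y^{j+1}$ such that
$$\zeta D_1|_{Y^j}=0,\qquad\zeta D_1|_{V^j}=\lambda .\tag{3.1}$$
Extend it by zero in other degrees.

c). Choose $w$ with $Y^{j+1}\subset Y_{<w}$. By a), the total degrees occurring in $Y_{<w}$ are bounded by some integer $N(\lambda)$.

The differential $\Lambda V$–module $I/I^2=\Lambda V\otimes Y$ has the quotient
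$$L=\Lambda V\otimes Y_{<w},$$
because $D$ does not lower the level. The map $D-d$ induces a derivation $\sigma:\Lambda V\to L$ of degree one. From $D^2=0$ we get $D\sigma+\sigma d=0$.

The matrix coefficients of $D$ on $L$ have degrees $\le N(\lambda)$. So $\phi$ annihilates all of them except the constants, and
$$A\otimes_{\Lambda V}L=A\otimes(Y_{<w},D_1)$$
as complexes. By (3.1), $1\otimes\zeta$ is an $A$–linear chain map from this complex to $A$. Its composition with $\sigma$ is the required $\theta$. ∎

**3.3. Theorem.** *Let $X$ be convex, rationally chain connected and simply connected. Then the minimal model of $H^*(X)$ has finitely many generators: $\dim V<\infty$.*

**Proof.** The mapping theorem of Félix and Halperin ([FHT2], Theorem 29.5) says that Lusternik–Schnirelmann category does not increase under a surjection of simply connected minimal Sullivan algebras. Products of $n+1$ elements of $H^{>0}$ vanish, so $\Lambda V$ has category at most $n$. Category bounds the length of non–zero products in cohomology. Consequently:

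(∗) *If $(\Lambda V,d)$ maps onto an algebra $\Lambda W$ with zero differential, then $W$ is concentrated in odd degrees and $\dim W\le n$.*

Suppose that $V^j\ne0$ for infinitely many odd $j$. Choose successively odd numbers $2n<j_0<j_1<\dots<j_n$ and non–zero forms $\lambda_i$ on $V^{j_i}$, so that $j_{i+1}>N(\lambda_i)$. Put
$$A_i=\Lambda(\xi_i,\dots ,\xi_n),\qquad\deg\xi_i=j_i,\qquad A_{n+1}=K .$$
Start with the augmentation $\phi_{n+1}:\Lambda V\to K$. Given $\phi_{i+1}:\Lambda V\to A_{i+1}$, Proposition 3.2 provides a derivation $\theta_i$ extending $\lambda_i$. Then
$$\phi_i=\phi_{i+1}+\xi_i\theta_i$$
is a morphism $\Lambda V\to A_i$. The linear part of $\phi_0$ is $\sum\lambda_i\xi_i$, so $\phi_0$ is surjective. This contradicts (∗).

Hence for large $j$ the quotient $\Lambda V/(V^{<j})=\Lambda V^{\ge j}$ lies in even degrees, and its differential vanishes. By (∗), $V^{\ge j}=0$. ∎

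## § 4. Quantum multiplication and the number of points

**4.1. The quantum Euler class.** Now let $X$ be Fano with nef tangent bundle. By Theorem 0.2, the preceding sections apply. Define the small quantum product, with all parameters equal to one:
$$a\star b=\sum_{d\ge0}ev_{3*}(ev_1^*a\cdot ev_2^*b),$$
where the $ev_i$ are the evaluation maps of $\overline{\mathcal M}_{0,3}(X,d)$. Since $X$ is Fano, the sum is finite, and $a\star b-ab$ consists of terms of smaller degree and the same parity.

The algebra $Q=(H,\star)$ is associative and supercommutative, $\operatorname{gr}Q=H$, and $\int a\star b=\int ab$. For distinct points $z_1,\dots ,z_m\in\mathbf P^1(k)$, $m\ge 3$, we have
$$\int_Xa_1\star\dots\star a_m=\sum_d\int_{\Gamma_d}ev_1^*a_1\cdots ev_m^*a_m .\tag{4.1}$$
Here $\Gamma_d$ is the fiber over $(z_1,\dots ,z_m)$ of the flat morphism $\overline{\mathcal M}_{0,m}(X,d)\to\overline M_{0,m}$. It contains the scheme of maps $\mathbf P^1\to X$ of degree $d$ as an open subset. The usual proofs of these facts ([BM], [FP]) use only smoothness over the stack of prestable curves and the resulting description of the boundary. They apply in the setting of 1.1.

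Let $\mathbf e\in Q$ be the image of the diagonal class $[\Delta]\in H\otimes H$ under $\star$. This is the quantum Euler class of Abrams [A] (see also [BP]). The integral $\int\mathbf e\star a$ is the supertrace of quantum multiplication by $a$.

**4.2. Proposition.** *We have $\mathbf e\star\mathbf e\ne0$, and $Q$ has a direct factor isomorphic to $K$.*

**Proof.** We use the positivity theorem of Fulton and Lazarsfeld in the following form. An irreducible cone of dimension $r$, in a nef bundle $\mathcal N$ of rank $r$ on a projective variety, has non–negative intersection number with the zero section. For ample bundles this is [FL], Theorem II, which holds in any characteristic. The nef case follows by applying it to the corresponding cone in $(\mathrm{Fr}^{a})^*\mathcal N\otimes\mathcal L$, with $\mathcal L$ an ample line bundle, and letting $a\to\infty$.

Take a rational curve on which $T_X$ is ample, and compose it with a polynomial of degree four with distinct roots $z_1,\dots ,z_4$. We get a map $u$ such that
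$$u(z_1)=\dots=u(z_4),\qquad H^1(\mathbf P^1,u^*T_X(-4))=0.$$
Thus the conditions $v(z_1)=v(z_2)$ and $v(z_3)=v(z_4)$ on a map $v:\mathbf P^1\to X$ are transversal at $u$. Let $Z$ be the irreducible component through $u$ of the locus they define, and put $m=\dim Z+4$.

On a subvariety of positive dimension in the scheme of maps, evaluation at a general point of $\mathbf P^1$ is not constant. We can therefore choose successively points $z_5,\dots ,z_m$, and hyperplanes through $u(z_i)$, whose inverse images in $Z$ have $u$ as an isolated common point. Let $h$ be the hyperplane class, and $\overline Z$ the closure of $Z$ in the coarse space of the corresponding $\Gamma_d$. The linear systems involved have no base points, so by [F], § 12.2,
$$\int_{\overline Z}ev_5^*h\cdots ev_m^*h>0 .\tag{4.2}$$

By (4.1),
$$\int_X\mathbf e\star\mathbf e\star h^{\star(m-4)}=\sum_d\int_{\Gamma_d}(ev_1,ev_2)^*[\Delta]\cdot(ev_3,ev_4)^*[\Delta]\cdot ev_5^*h\cdots ev_m^*h .$$
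On the coarse space, $[\Gamma_d]$ is an effective cycle with rational coefficients. Its refined intersection with $\Delta\times\Delta\subset X^4$ is obtained by intersecting an effective sum of cones with the zero section of the nef bundle
$$\mathcal N=ev_1^*T_X\oplus ev_3^*T_X .$$
Cutting by general hyperplanes, we see that each cone contributes a non–negative number. By transversality, one of the cones is $\mathcal N|_{\overline Z}$, and it contributes (4.2). Hence $\mathbf e\star\mathbf e\ne0$.

If $a$ lies in the nilradical of $Q$, then $\int\mathbf e\star a\star b=0$ for all $b$, being the supertrace of a nilpotent operator. So the nilradical annihilates $\mathbf e$. Since $\mathbf e\star\mathbf e\ne0$, the class $\mathbf e$ is not nilpotent. It is therefore invertible in one of the local factors of $Q$. That factor has zero nilradical, and so equals $K$. ∎

We denote by $\mathfrak o$ the corresponding reduced point of $\operatorname{Spec}Q$.

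**4.3. Proof of Theorem 0.3 a), b).** By Lemma 3.1.1, case ii), there is a free resolution $(\Lambda V,D)\to Q$. Its linearization at $\mathfrak o$ is an odd differential on $V$, which computes the André–Quillen homology of $Q$ at this point. This homology depends only on the local ring, which is $K$, so it vanishes. By Theorem 3.3, $V$ is finite–dimensional. Therefore
$$\dim V^{even}=\dim V^{odd}.\tag{4.3}$$

We now apply Halperin's theorem ([H]; [FHT2], Proposition 32.10). It concerns a simply connected minimal Sullivan algebra whose space of generators and whose cohomology are both finite–dimensional. If (4.3) holds, it says that the cohomology is the quotient of a polynomial ring on variables of even degree by a regular sequence. This proves a).

The formula for $P_X$ follows from the Koszul complex. Take a minimal presentation, and arrange the $d_i$ and the $e_i$ in increasing order. When $x_1,\dots ,x_{i-1}$ are put equal to zero, at least $r-i+1$ relations must survive, and none has a linear term. Hence $e_i\ge2d_i$. Since
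$$\sum(e_i-d_i)=\deg P_X=n,$$
there are finitely many possibilities for given $n$. Moreover,
$$\chi(X)=\prod\frac{e_i}{d_i}\le\prod2^{e_i-d_i}=2^n .$$
The powers of $h$ give $\chi(X)\ge n+1$. ∎

**4.4. Proof of Theorem 0.3 c).** We first show that a torus $\mathbf T$ acting on $H$, and preserving both the grading and $\star$, acts trivially. Such a torus also preserves the cup product.

Choose a minimal presentation of $H$ in which the $x_i$ and the $f_i$ are eigenvectors, with characters $\chi_i$ and $\psi_i$. As in [ST], the $x_i$ generate $Q$ and satisfy there relations $\tilde f_i=f_i+(\text{lower terms})$. We can take $\tilde f_i$ to have character $\psi_i$. Comparing dimensions, we get
$$Q=K[x_1,\dots ,x_r]/(\tilde f_1,\dots ,\tilde f_r).$$

The point $\mathfrak o$ is fixed by the connected group $\mathbf T$. Since it is reduced, the $d\tilde f_i$ form a basis of the cotangent space of $\mathbf A^r$ at $\mathfrak o$. So do the $dx_i$. After renumbering, therefore, $\psi_i=\chi_i$. The Koszul complex gives, for $g\in\mathbf T$,
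$$\sum_j\operatorname{tr}\bigl(g\,|\,H^{2j}(X)\bigr)\,t^j=\prod_{i=1}^r\frac{1-\chi_i(g)\,t^{e_i}}{1-\chi_i(g)\,t^{d_i}} .\tag{4.4}$$
For general $g$, the value at $t=1$ is the product of $e_i/d_i$ over those $i$ for which $\chi_i$ is trivial. Thus the character of $H$ is constant, and $\mathbf T$ acts trivially.

Let $X$ be defined over $\mathbf F_q$. The stacks of stable maps are then defined over $\mathbf F_q$ as well, so Frobenius acts on $\bigoplus_jH^{2j}(X)(j)$ preserving $\star$. The Zariski closure of the group generated by its semisimple part is diagonalizable. We have just seen that its identity component is trivial. Hence all eigenvalues on $H^{2j}(X)(j)$ are roots of unity. The formula for the number of points follows from the Lefschetz trace formula. ∎

**4.5. Comments and supplements.**

a). *A numerical criterion.* Let $X$ be any smooth connected projective variety over $k$ with nef tangent bundle. Then $\chi(X)>0$ if $X$ is Fano, and $\chi(X)=0$ otherwise.

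The first case is Theorem 0.3. In the second, [KW], Theorem 1.7, gives a smooth morphism $X\to M$ with $m=\dim M>0$ and $T_M$ numerically flat. By [FL], $0\le c_m(T_M)\le c_1(T_M)^m=0$. Hence the top Chern number of $X$ vanishes.

b). *The role of the hypotheses.* Nefness of $T_X$ along non–rational curves enters the argument only through Theorem 0.2 and Proposition 4.2. Convexity cannot be dropped. A smooth cubic threefold is a simply connected Fano variety with non–zero third cohomology.

c). *What remains open.* We have not shown that the numbers $d_i,e_i$ are those of a flag space. Nor have we shown that all cohomology classes are algebraic. Over a finite field this would follow from Theorem 0.3 c), together with the Tate conjecture and the semisimplicity of Frobenius.

## References

[A] L. Abrams. *The quantum Euler class and the quantum cohomology of the Grassmannians.* Israel J. Math., 117 (2000), 335–352.

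[AO] D. Abramovich, F. Oort. *Stable maps and Hurwitz schemes in mixed characteristics.* Contemp. Math., 276 (2001), 89–100.

[BM] K. Behrend, Yu. Manin. *Stacks of stable maps and Gromov–Witten invariants.* Duke Math. J., 85 (1996), 1–60.

[Bd] T. Braden. *Hyperbolic localization of intersection cohomology.* Transform. Groups, 8 (2003), 209–216.

[Br] B. Briggs. *Vasconcelos' conjecture on the conormal module.* Invent. Math., 227 (2022), 415–428.

[BI] B. Briggs, S. B. Iyengar. *Rigidity properties of the cotangent complex.* arXiv:2010.13314.

[BP] A. S. Buch, R. Pandharipande. *Tevelev degrees in Gromov–Witten theory.* arXiv:2112.14824.

[CP] F. Campana, T. Peternell. *Projective manifolds whose tangent bundles are numerically effective.* Math. Ann., 289 (1991), 169–187.

[dJ] A. J. de Jong. *Smoothness, semi–stability and alterations.* Publ. Math. IHES, 83 (1996), 51–93.

[D] P. Deligne. *Théorie de Hodge, III.* Publ. Math. IHES, 44 (1974), 5–77.

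[ESS] D. Erman, S. V. Sam, A. Snowden. *Big polynomial rings and Stillman's conjecture.* Invent. Math., 218 (2019), 413–439.

[FHT1] Y. Félix, S. Halperin, J.–C. Thomas. *The homotopy Lie algebra for finite complexes.* Publ. Math. IHES, 56 (1982), 179–202.

[FHT2] Y. Félix, S. Halperin, J.–C. Thomas. *Rational homotopy theory.* Graduate Texts in Math., vol. 205, Springer, 2001.

[FK] M. Finkelberg, A. Kuznetsov. *Global intersection cohomology of quasimaps' spaces.* Int. Math. Res. Notices, 1997, no. 7, 301–328.

[F] W. Fulton. *Intersection theory.* Second edition, Springer, 1998.

[FL] W. Fulton, R. Lazarsfeld. *Positive polynomials for ample vector bundles.* Ann. of Math., 118 (1983), 35–60.

[FP] W. Fulton, R. Pandharipande. *Notes on stable maps and quantum cohomology.* arXiv:alg-geom/9608011.

[Fu] K. Furukawa. *Convex separably rationally connected complete intersections.* arXiv:1311.6181.

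[Ga] D. Gaitsgory. *Contractibility of the space of rational maps.* Invent. Math., 191 (2013), 91–196.

[Gi] A. Givental. *Equivariant Gromov–Witten invariants.* Int. Math. Res. Notices, 1996, no. 13, 613–663.

[GS] I. Grojnowski, N. I. Shepherd–Barron. *Recognizing flag varieties and reductive groups.* arXiv:2509.03504.

[H] S. Halperin. *Finiteness in the minimal models of Sullivan.* Trans. AMS, 230 (1977), 173–199.

[HS] S. Halperin, J. Stasheff. *Obstructions to homotopy equivalences.* Adv. in Math., 32 (1979), 233–279.

[HMT] C. Hertling, Yu. Manin, C. Teleman. *An update on semisimple quantum cohomology and F–manifolds.* Proc. Steklov Inst. Math., 264 (2009), 62–69.

[JL] T. Jiang, J. Li. *Homogeneity of convex rationally connected varieties.* arXiv:2612.40929.

[KW] A. Kanemitsu, K. Watanabe. *Projective varieties with nef tangent bundle in positive characteristic.* arXiv:2012.09419.

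[Ko] J. Kollár. *Rational curves on algebraic varieties.* Springer, 1996.

[LO] Y. Laszlo, M. Olsson. *The six operations for sheaves on Artin stacks, II.* Publ. Math. IHES, 107 (2008), 169–210.

[O] M. Olsson. *Fujiwara's theorem for equivariant correspondences.* J. Algebraic Geom., 24 (2015), 401–497.

[ST] B. Siebert, G. Tian. *On quantum cohomology rings of Fano manifolds and a formula of Vafa and Intriligator.* Asian J. Math., 1 (1997), 679–695.

[TW] Y. Takahashi, K. Watanabe. *Fano 4–folds with nef tangent bundle in positive characteristic.* arXiv:2210.17055.

[W] K. Watanabe. *Low–dimensional projective manifolds with nef tangent bundle in positive characteristic.* Comm. Algebra, 45 (2017).
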